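# Open books with large fractional Dehn twist coefficient are Stein fillable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every open book with connected binding and fractional Dehn twist coefficient greater than 2 supports a Stein fillable contact structure. The constant 2 is optimal. If the page has genus at least two, the monodromy is even a product of right-handed Dehn twists. For the one-holed torus we determine all Stein fillable monodromies with coefficient at least 2. Infinitely many of them are not such products, so the L-space hypothesis in a theorem of Lisca cannot be removed.

## 1. Introduction

Let $S$ be a compact oriented surface with boundary. For $\varphi\in\mathrm{Mod}(S)$, let $(Y_\varphi,\xi_\varphi)$ be the contact manifold supported by the open book $(S,\varphi)$. Call $\varphi$ *Stein* if $\xi_\varphi$ is Stein fillable, and *positive* if it is a possibly empty product of right-handed Dehn twists. Positive classes are Stein. We study which classes are Stein, and when the converse holds:
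$$\varphi\text{ Stein}\ \Longrightarrow\ \varphi\text{ positive}.\tag{$*$}$$

When $\partial S$ is connected, $\delta$ denotes the right-handed boundary twist and $c(\varphi)$ the fractional Dehn twist coefficient. On the one-holed torus $T$, fix curves $a,b$ meeting once and put $x=t_a$, $y=t_b$. The class $\Delta^2=(xy)^3$ is central, and $\delta=\Delta^4$.

### Previous results

The implication $(*)$ holds for planar pages, by Wendl [We]. It fails for every non-planar page other than $T$, by Wand [Wa1], Baker–Etnyre–Van Horn-Morris [BEV] and Brejevs–Wand [BW1]. For $T$, Lisca [Lis] proved $(*)$ when $Y_\varphi$ is an L-space, and listed the Stein classes in that case. They all have $c<1$. The preprint [BW2] announces counterexamples on $T$, which we discuss in Remark 1.5.

For connected binding, Honda–Kazez–Matić [HKM2] showed that a pseudo-Anosov monodromy with $c\ge1$ supports a *weakly* fillable structure. They also found non-positive classes on $T$ with arbitrarily large $c$. Honda [Ho] suggested that many such classes, if not all, are not Stein. I know of no earlier result deducing Stein fillability from a lower bound on $c$.

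### New results

**Theorem 1.1.** *Suppose $\partial S$ is connected and $c(\varphi)>2$. Then $\varphi$ is Stein. If $S$ has genus at least two, then $\varphi$ is positive.*

**Theorem 1.2.** *Let $h\in\mathrm{Mod}(T)$ with $c(h)\ge2$. Then $h$ is Stein if and only if it is not conjugate to $\delta^2y^{-q}$ with $q\ge20$.*

Since $c(\delta^2y^{-q})=2$, the bound in Theorem 1.1 cannot be weakened.

**Theorem 1.3.** *For $d\ge1$ and $p,q\ge0$, let $h(d,p,q)=\Delta^{2d}x^py^{-q}$.*

1. *$h(d,p,q)$ is positive if and only if $q\le p+5d-1$.*
2. *$h(d,p,q)$ is Stein if and only if it is positive, or $d\ge5$, or $d=4$ and $p\ge1$.*

Positivity on $T$ is decidable by Orevkov's algorithm [Or], so the new content is part 2. It extends $(*)$ to this family for $d=2,3$, where the manifolds are not L-spaces. It also shows that $(*)$ fails for every $d\ge4$. For example,
$$\delta^2xy^{-q}\ \text{ is Stein and not positive for all } q\ge21 .$$

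**Theorem 1.4.** *Let $h\in\mathrm{Mod}(T)$ have $c(h)\ge2$, and suppose $h$ is not conjugate to $\delta^2y^{-q}$ with $q\geq 0$. Then $\xi_h$ has simply connected Stein fillings with arbitrarily large $b_2^+$. The canonical contact structure on the Brieskorn manifold $\Sigma(2,3,r)$ has such fillings if and only if $r\ge13$.*

Stenhede [St] recently found genus one open books with arbitrarily large Stein fillings. His bindings are disconnected.

Together with [Lis] and [Ba1], these theorems decide Stein fillability for all classes on $T$, except pseudo-Anosov classes with $c\in\{1,3/2\}$ outside the family of Theorem 1.3. I do not settle that remaining case.

**Remark 1.5.** Theorem 1 of [BW2] states that $\delta x^5y^{-q}$ is Stein and not positive for all $q\ge15$. The fillability assertion contradicts Theorem 1.3.

It also contradicts the published work of Li–Mak–Yasui [LMY]. Indeed, $\delta x^{-5}$ is positive, so the assertion would make $\delta^2y^{-q}$ Stein for all $q$. Then $\xi_{\delta^2}$ would have Stein fillings containing arbitrarily long chains of $(-2)$-spheres. But $\xi_{\delta^2}$ has a Calabi–Yau cap, namely a neighbourhood of a fibre and a section in an elliptic K3 surface. By [LMY], its Stein fillings therefore have bounded Betti numbers.

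The argument of [BW2] applies a theorem of Min and Nonino on Whitehead link surgeries, and the discrepancy appears to be one of chirality. The manifold $Y_{\delta x^py^q}$ is $(p,q)$-surgery on the Whitehead link whose $(1,1)$-surgery is $\Sigma(2,3,7)$. This is the mirror image of the Whitehead link with positive L-space surgeries. We make no use of [BW2].

## 2. Conventions and quoted results

Mapping classes are composed as functions. Write $f\le f'$ if $f^{-1}f'$ is positive. The positive classes form a conjugation-invariant monoid. Hence such inequalities may be multiplied and conjugated, and deleting a right-handed twist from a word gives a smaller class. For chain relations, generating sets and the change of coordinates principle, see [FM].

**(F1)** A nonseparating curve on a page can be made Legendrian, with contact framing equal to the page framing. Legendrian surgery on it multiplies the monodromy by the right-handed twist, and extends any Stein filling by a 2-handle (see [Et2]). If $\partial S$ is connected, each separating right-handed twist is a product of nonseparating ones. So if $f\le f'$ and $f$ is Stein, then $f'$ is Stein. We write $Z_f$ for the Lefschetz filling given by a factorization of $f$ into nonseparating right-handed twists.

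**(F2)** A product of Stein classes is Stein [Ba2, BEV].

**(F3)** The structure $\xi_{\Delta^2y^{-j}}$ is tight for every $j$ [Ba1, Theorem 4.2], and Legendrian surgery preserves tightness [Wa2]. Since $\Delta^2\ge x$, the class $\delta y^{-j}x^{-1}$ supports a tight structure for every $j$.

**(F4)** Let $\xi$ be tight, and let $K$ be a fibred knot with fibre $V$ and pseudo-Anosov monodromy. If $K$ has a transverse representative with self-linking number $-\chi(V)$, then its open book supports $\xi$ [EV, Corollary 1.3].

**(F5)** Stabilize $(T,w)$ along a boundary-parallel arc. The result is $(T_2,t_sw)$, where $T_2\supset T$ is a two-holed torus and $s$ encircles the new hole. Let $a'$ be the band sum of $a$ and $s$ along an arc disjoint from $b$. Then the Legendrian realization of $a'$ is a stabilization of the Legendrian realization of $a$. Both signs of stabilization occur, according to the side of $a$ from which the arc leaves [Et1, Lemma 3.3].

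## 3. Pages of genus at least two

In this section $S$ has genus $g\ge2$ and connected boundary. We first use positive classes to move arcs to the right. We then show that $\delta^2$ dominates every class that fixes a nonseparating arc.

### 3.1 Moving arcs

Identify $\partial S$ with $\mathbb R/\mathbb Z$ so that the coordinate increases to the right for an observer facing into $S$. A *based arc* is an oriented, essential, properly embedded arc $\alpha$, together with a lift $s(\alpha)\in\mathbb R$ of its initial point. Let $e(\alpha)\in(s(\alpha),s(\alpha)+1)$ be the lift of its terminal point. In an isotopy the endpoints may slide, and the lifts follow them.

The group $\mathrm{Mod}(S)$ acts on isotopy classes of based arcs, and $\delta$ acts by adding 1 to $s$. Let $\bar\alpha$ be the reversed arc, based so that $s(\bar\alpha)=e(\alpha)$.

Identify one boundary line of the universal cover of $S$ with $\mathbb R$. A based arc lifts to an arc that starts at $s(\alpha)$ and ends on another boundary line. Ordering those lines from left to right gives a $\mathrm{Mod}(S)$-invariant total order $\preceq$ on classes of based arcs. We use three standard properties.

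- If $\alpha,\beta$ are disjoint and $s(\alpha)<s(\beta)$, then $\alpha\preceq\beta$.
- Fix a hyperbolic metric with geodesic boundary. Each class has a unique geodesic representative orthogonal to $\partial S$. These representatives intersect minimally, and for them $\alpha\preceq\beta$ if and only if $s(\alpha)\le s(\beta)$.
- The coefficient $c$ is the translation number of this action (see [IK]). In particular, $c(\varphi)>2$ implies $\delta^2(\beta)\preceq\varphi(\beta)$ for every $\beta$.

Write $\alpha\Rightarrow\beta$ if $\beta=P(\alpha)$ for some positive $P$. This relation is transitive.

**Lemma 3.1.** *Let $\alpha,\omega$ be disjoint nonseparating based arcs with $s(\alpha)<s(\omega)<e(\alpha)$.*

*(a) If $e(\alpha)<e(\omega)<s(\alpha)+1$, then $\omega=t_\gamma(\alpha)$ for a curve $\gamma$ meeting $\alpha$ once.*

*(b) If $e(\omega)>s(\alpha)+1$, then $\alpha\Rightarrow\omega$.*

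*(c) If $e(\omega)<e(\alpha)$, then $\alpha\Rightarrow t_\gamma(\omega)$ for a curve $\gamma$ meeting $\omega$ once.*

*Moreover, $\alpha\Rightarrow\bar\alpha$ for every nonseparating $\alpha$.*

*Proof.* (a) Let $\gamma$ be the union of $\alpha$, $\omega$ and the boundary intervals $[s(\alpha),s(\omega)]$ and $[e(\alpha),e(\omega)]$, pushed into the interior. It meets $\alpha$ once. The arc $t_\gamma(\alpha)$ follows the first interval, then $\omega$, then the second interval backwards. Sliding its endpoints gives $\omega$.

(b), (c) In both cases the endpoints of $\omega$ have lifts $r_1<r_2$ in $(s(\alpha),e(\alpha))$. We claim that the intervals $(r_1,r_2)$ and $(e(\alpha),s(\alpha)+1)$ lie in the same component of $S\setminus(\alpha\cup\omega)$.

This is clear if that surface is connected. Otherwise it has two components. Since neither arc separates $S$, the two sides of each arc lie in different components. The component containing $(s(\alpha),r_1)$ therefore contains neither of the two intervals, which proves the claim.

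Let $\eta$ be an arc in this complement from the first interval to the second, with $s(\eta)\in(r_1,r_2)$. Its endpoints alternate with those of $\alpha$, so it is nonseparating and (a) applies to $(\alpha,\eta)$. In case (b), part (a) also applies to $(\eta,\omega)$. In case (c) it applies to $(\omega,\eta)$.

For the last assertion, choose $\eta$ disjoint from $\alpha$, running from $(s(\alpha),e(\alpha))$ to $(e(\alpha),s(\alpha)+1)$. Apply (a) to $(\alpha,\eta)$ and to $(\eta,\bar\alpha)$. ∎

The next proof is modelled on Lickorish's reduction of intersection numbers and on the sequences of arcs in [HKM1].

**Proposition 3.2.** *If $\alpha\preceq\beta$ are nonseparating based arcs, then $\alpha\Rightarrow t_\gamma(\beta)$ for some curve $\gamma$ meeting $\beta$ once.*

*Proof.* If $\alpha\Rightarrow\beta$, any curve meeting $\beta$ once will do. Take geodesic representatives and induct on the number $i$ of their transverse intersections.

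Replacing $\alpha$ by $\bar\alpha$ repeatedly, we may assume $s(\alpha)\le s(\beta)<e(\alpha)$. If $s(\alpha)=s(\beta)$, then $\alpha=\beta$ and we are done. Otherwise the underlying arcs are distinct, and if $i=0$ Lemma 3.1 applies.

Suppose $i>0$, and let $z$ be the first point of $\beta$ that lies on $\alpha$. Define $\omega$ as follows. Start just to the left of $s(\beta)$, run parallel to $\beta$ until just before $z$, turn left, and run parallel to $\alpha$ to the boundary. This arc is embedded, is disjoint from $\alpha$, and meets $\beta$ fewer than $i$ times.

In the universal cover, two crossing orthogonal geodesic arcs cannot end on a common boundary line. Hence $\omega$ is essential and $\omega\prec\beta$.

If $\beta$ reaches $z$ from the left side of $\alpha$, then $\omega$ follows $\alpha$ forwards, and $e(\omega)$ is slightly larger than $e(\alpha)$. The endpoints alternate, so $\omega$ is nonseparating. Lemma 3.1(a) gives $\alpha\Rightarrow\omega$, and we apply induction to $(\omega,\beta)$.

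Otherwise $\omega$ follows $\alpha$ backwards, and $e(\omega)$ is slightly larger than $s(\alpha)+1$. If $\omega$ is nonseparating, use Lemma 3.1(b) and induction.

It remains to treat the case where $\omega$ separates. It then cuts off a subsurface $R$ of positive genus, disjoint from $\alpha$, which meets $\partial S$ in $I=[e(\omega)-1,s(\omega)]$. There is a nonseparating properly embedded arc in $R$ that is disjoint from $\beta$. Indeed, either some component of $\beta\cap R$ is nonseparating and we take a parallel copy, or some component of $R\setminus\beta$ has positive genus and we choose the arc there.

Slide those endpoints of this arc that lie on $\omega$ into $I$, along disjoint subarcs of $\omega$. The resulting arc $\omega'$ is nonseparating, is disjoint from $\alpha$ and $\omega$, and meets $\beta$ at most $|\omega\cap\beta|<i$ times. Orient it from its right endpoint to its left endpoint, with $s(\omega')\in I$. Then $\omega'\preceq\omega\prec\beta$, and $\alpha\Rightarrow\omega'$ by Lemma 3.1(b). Apply induction to $(\omega',\beta)$. ∎

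### 3.2 Classes that fix an arc

The conjugation trick in the next proof comes from the constructions of arbitrarily long positive factorizations in [DKP, BMV].

**Proposition 3.3.** *Let $\beta$ be a nonseparating based arc and $\gamma$ a curve meeting it once. If $\psi(\beta)=\beta$, then $t_\gamma\psi\le\delta^2$.*

*Proof.* The class $\psi$ is supported in the complement $S_0$ of a neighbourhood of $\beta\cup\partial S$. This surface has genus $g-1\ge1$ and two boundary curves $\partial_1,\partial_2$, each meeting $\gamma$ once.

Choose a chain $c_1,\dots,c_{2g}$ with $c_{2g}=\gamma$ such that $S_0$ is a neighbourhood of $c_1\cup\dots\cup c_{2g-1}$. Write $t_i=t_{c_i}$. The chain relations give
$$D:=t_{\partial_1}t_{\partial_2}=(t_1\cdots t_{2g-1})^{2g},\qquad \delta=(t_1\cdots t_{2g})^{4g+2}.$$

*Step 1: $\psi\le D^N$ for some $N\geq 0$.* The group $\mathrm{Mod}(S_0)$ is generated by $t_{\partial_1}$, $t_{\partial_2}$ and the conjugates of $t_1$. Since $D$ is central in this group, each of these generators and each of their inverses is at most $D$. Take $N$ to be the length of a word for $\psi$.

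*Step 2: an auxiliary positive class.* In this proof put $a=c_1$ and $b=c_{2g-1}$. The classes of $a$, $b$ and $\partial_1$ in $H_1(S;\mathbb Z/2)$ are nonzero. They are distinct, as one sees by intersecting with $c_{2g}$ and $c_{2g-2}$. Also $[\partial_1]=[\partial_2]$.

So $a$ and $\partial_2$ are disjoint nonseparating curves in the connected surface $S\setminus b$. Choose a curve $v\subset S\setminus b$ meeting each of them once, and put
$$\Psi_1=t_\gamma t_bt_{\partial_1}t_\gamma,\qquad \Psi_2=t_vt_{\partial_2}t_at_v,\qquad \Psi=\Psi_2\Psi_1 .$$
Recall that $t_ut_{u'}(u)=u'$ when $u,u'$ meet once. Thus $\Psi_1$ fixes $a$ and sends $\partial_1$ to $b$, while $\Psi_2$ fixes $b$ and sends $a$ to $\partial_2$. Therefore
$$\Psi(a)=\partial_2,\qquad\Psi(\partial_1)=b .$$

*Step 3: $D^N\le\Psi$ for every $N\geq 0$.* Put $A=t_at_b$ and $G=t_a^nt_{\partial_1}^{-n}$. By Step 2, $\Psi G=t_{\partial_2}^nt_b^{-n}\Psi$. Hence
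$$\Psi=(DA^{-1})^n\cdot G\Psi G^{-1}\ \ge\ (DA^{-1})^n .$$
The chain relation gives $D\ge A^2$. Taking $n=2N$, we get $\Psi\ge D^N(DA^{-2})^N\ge D^N$.

*Step 4: $t_\gamma\Psi\le\delta^2$.* We have $\delta\ge(t_1t_2t_3)^{4g+2}$, so $\delta$ dominates every positive word of length at most 5 in $t_1,t_2,t_3$. By the homology computation in Step 2, the chains $(b,\gamma,\partial_1)$ and $(a,v,\partial_2)$ are nonseparating. So they are images of $(c_1,c_2,c_3)$ under mapping classes.

Since $\delta$ is central, it follows that $\Psi_2\le\delta$ and $\Psi_1t_\gamma\le\delta$. Thus $\Psi t_\gamma\le\delta^2$, and conjugating gives $t_\gamma\Psi\le\delta^2$.

Altogether, $t_\gamma\psi\le t_\gamma D^N\le t_\gamma\Psi\le\delta^2$. ∎

**Proof of Theorem 1.1 for $g\ge2$.** Put $f=\delta^{-2}\varphi$ and choose a nonseparating based arc $\beta$. Since $c(\varphi)>2$, we have $f^{-1}(\beta)\preceq\beta$.

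By Proposition 3.2, $Pf^{-1}(\beta)=t_\gamma(\beta)$ for a positive $P$ and a curve $\gamma$ meeting $\beta$ once. So $\psi=t_\gamma^{-1}Pf^{-1}$ fixes $\beta$. Then
$$\varphi=\delta^2(t_\gamma\psi)^{-1}\cdot P,$$
which is positive by Proposition 3.3. ∎

## 4. Positive classes on the one-holed torus

From now on the page is $T$, and $a,b,x,y$ are as in the introduction.

**Lemma 4.1.** *If $q\le p+5d-1$, then $h(d,p,q)$ is positive.*

*Proof.* Put $x_i=y^ixy^{-i}$. The braid relation gives $\Delta^2=xy^2xy^2$, and
$$\Delta^2y^{-4}=x_ix_{i+2},\qquad x_ix_{i+1}=x_{i+1}y,\qquad x_{-1}x=yx_{-1}.$$
Let $P_d=\Delta^{2d}y^{-(5d-1)}$. We claim that $P_d=Qx_i$ for some positive $Q$ and some $i$. This holds for $d=1$. If it holds for $d$, then
$$P_{d+1}=Qx_i\cdot x_{i+1}x_{i+3}\cdot y^{-1}=Qx_{i+1}x_{i+4}.$$
Since $P_d$ commutes with $y$, we may take $i=-1$. Then $P_dx^py^{-p}=Qx_{p-1}$ is positive, and it is conjugate to $h(d,p,p+5d-1)$. Smaller values of $q$ follow. ∎

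**Lemma 4.2.** *Let $p,q\ge1$, and let $f$ be positive and conjugate to $h(d,p,q)$. Then*
$$b_2^+(Z_f)=d-1,\qquad b_2^-(Z_f)=5d-1+p-q .$$
*Also, the factorizations $y^q$ and $\Delta^2y^q=xy^2xy^{q+2}$ give $b_2^-(Z_{y^q})=q-1$ and $b_2^-(Z_{\Delta^2y^q})=q+4$.*

*Proof.* Counting exponent sums, the factorization of $f$ has $6d+p-q$ twists. The trace of $f$ on $H_1(T)$ is $\pm(2+pq)$, so $Y_f$ is a rational homology sphere. Hence $b_1(Z_f)=0$, and the intersection form is nondegenerate of rank $6d+p-q-2$.

The manifold $Z_f$ is the double cover of $B^4$ branched along an oriented braided surface bounded by the closed 3-braid $f$. So its signature is the signature of that link. This equals $-4d-p+q$ by Erle's formula [Er], and the first assertion follows.

The last two factorizations give the negative definite root lattices $A_{q-1}$ and $D_{q+4}$. ∎

**Proof of Theorem 1.3(1).** Sufficiency is Lemma 4.1. Conversely, let $h=h(d,p,q)$ be positive. We may assume $q\ge1$. If $p\ge1$, the required inequality is $b_2^-(Z_h)\ge0$.

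If $p=0$, put $n=\lceil d/2\rceil$. Then $f=h^{-1}\delta^n$ is $y^q$ or $\Delta^2y^q$. Concatenating factorizations of $h$ and $f$ gives a factorization of $\delta^n$. By the Kas–Moishezon classification of genus one Lefschetz fibrations, its filling is the complement of a fibre and a section in the elliptic surface $E(n)$. So it has $b_2^-\le10n-2$.

This filling contains $Z_f$. Thus $q-1\le10n-2$ if $d=2n$, and $q+4\le10n-2$ if $d=2n-1$. In both cases $q\le5d-1$. ∎

## 5. The genus one construction

The following proposition removes arbitrarily many boundary twists using two 2-handles.

**Proposition 5.1.** *Let $m,k\ge1$ and suppose $j=m+k-1\ge5$. Then the contact manifold supported by $\delta^2xy^{-k}$ is obtained from the one supported by $\delta^{m+1}y^{-j}x^{-1}$ by two Legendrian surgeries.*

Fix a Liouville form $\lambda$ on $T$ whose pullbacks to $a$ and $b$ vanish. For any $w\in \mathrm{Mod}(T)$, the Thurston–Winkelnkemper construction gives a slab $T\times(-1,1)\subset Y_w$, away from the binding, on which $\xi_w=\ker(dt+\lambda)$. Let $L=a\times\{0\}$. This is the Legendrian realization of $a$.

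### 5.1 Boundary twists as surgeries on a stabilized curve

The first lemma trades powers of $\delta$ for twists about a nonseparating curve on another genus one page. A related exchange, for circle bundles, appears in [St].

**Lemma 5.2.** *Let $j\ge5$ and $w=\delta y^{-j}x^{-1}$, and let $L'$ be either stabilization of $L\subset Y_w$. Legendrian surgery on $m\geq 1$ Legendrian push-offs of $L'$ yields the contact manifold supported by $\delta^{m+1}y^{-j}x^{-1}$.*

*Proof.* In $\mathbb R^3/\mathbb Z^3$ consider the disjoint circles
$$C_1=\{(*,0,\tfrac12)\},\qquad C_2=\{(\tfrac12,*,0)\},\qquad C_3=\{(0,\tfrac12,*)\}.$$
Cyclic permutation of the coordinates preserves orientation and permutes these circles. Let $\mu_i$ be the meridian of $C_i$, and let $\ell_i$ be its longitude given by translation. Let $M(r_1,r_2,r_3)$ be the result of surgery with coefficients $r_i$ in these bases.

The third coordinate identifies the exterior of $C_3$ with $T\times S^1$. The circles $C_1,C_2$ are copies of $a,b$ on different fibres, and $\ell_1,\ell_2$ are their page framings. Filling along $\ell_3$ gives the open book with trivial monodromy. Its binding has meridian $\ell_3$ and page longitude $-\mu_3$. Multiplying the monodromy by $\delta^n$ is $(-1/n)$-surgery on the binding, which is the filling along $\ell_3+n\mu_3$. Therefore:

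> $M(-1/p,-1/q,n)$ has an open book with monodromy conjugate to $\delta^nx^py^q$. Its binding is the core of the third filling, and its pages have boundary slope $\mu_3$.

This description holds for either orientation of the pages. By symmetry it holds for each coordinate direction.

In particular, $Y_w=M(1,1/j,1)$. The knot $L$ is parallel to $\ell_1$, so it is isotopic to the core of the first filling. Its meridian is $\mu_1+\ell_1$ and its contact framing is $\ell_1$. The contact framing of $L'$ is therefore
$$\ell_1-(\mu_1+\ell_1)=-\mu_1 .$$

Legendrian surgery on $m$ push-offs of $L'$ takes place in a standard neighbourhood of $L'$. Smoothly it is $(-1/m)$-surgery with respect to the contact framing, so it fills along $(\mu_1+\ell_1)+m\mu_1$. The result is
$$Y'=M(m+1,1/j,1),$$
with a contact structure $\xi'$ that is tight by (F3).

Now use the *first* coordinate. It gives $Y'$ an open book with monodromy conjugate to $\delta^{m+1}y^{-j}x^{-1}$. This class has trace $2-j$, so it is pseudo-Anosov. Let $V$ be the part of a page outside the first filling. It is a one-holed torus of boundary slope $\mu_1$. We may thus take $\partial V$ to be one more Legendrian push-off $L''$ of $L'$. In $Y'$, the knot $L''$ is isotopic to the binding.

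The surface $V$ avoids the surgery, so the classical invariants of $L''$ with respect to $V$ can be computed in $Y_w$. There $tb(L')=0$, so $tb(L)=1$. Since $\xi_w$ is tight, the Bennequin inequality $tb+|rot|\le1$ forces $rot(L)=0$. Hence $tb(L'')=0$ and $rot(L'')=\pm1$.

For one orientation of $L''$, its positive transverse push-off has self-linking number $1=-\chi(V)$. By (F4), the new open book supports $\xi'$. ∎

### 5.2 Returning to the one-holed torus

**Lemma 5.3.** *Suppose $\xi_w$ is tight and $wx$ is pseudo-Anosov. Then $\xi_{\delta wx}$ is obtained from $\xi_w$ by Legendrian surgery on a two-component link, one component of which is Legendrian isotopic to a stabilization of $L$.*

*Proof.* *Step 1: the smooth link.* Let $a_1$ be a parallel copy of $a$ in $T$. Let $\rho_0$ be the subarc of $b$ that joins $a_1$ to $a$ outside the annulus between them. A neighbourhood $P$ of $a\cup\rho_0\cup a_1$ is a pair of pants. Draw $P$ as a disc with two holes, encircled by $a$ and $a_1$. A curve $c_0$ parallel to its outer boundary is parallel to $\partial T$.

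Surgery on $a\cup c_0$, with coefficients $-1$ relative to the page, multiplies the monodromy by $\delta x$. We slide $c_0$ over $a$. Draw the framed push-off of $a$ just outside $a$, with its left-handed full twist at the end of $\rho_0$. Band it to $c_0$ on the opposite side of $a$. The resulting curve shrinks to $a_1$, apart from a finger along $\rho_0$ that ends in the twist.

The same surgery is therefore described, inside $P\times(-1,1)$, by the following framed link $J$. Take $a\cup a_1$, insert a left-handed full twist in the two strands joined by $\rho_0$, and use the coefficients $-1$ on $a$ and $-2$ on $a_1$.

*Step 2: a Legendrian graph.* Perturb $b$, away from $a\cap b$, to an oriented curve $b'$ with $\int_{b'}\lambda=\varepsilon$, where $\varepsilon>0$ is small. Its Legendrian lift, starting above $a\cap b$ at height $\varepsilon$, is an arc $\rho$ from $L_1=a\times\{\varepsilon\}$ to $L$. The interior of $\rho$ misses $L\cup L_1$.

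Let $R$ be a thin surface around $L\cup\rho\cup L_1$, tangent to $\xi_w$ along this graph. It is transverse to $\partial_t$. Move $L_1$ smoothly a short distance along $\rho$, and then project vertically to the page. This is a smooth isotopy carrying $(R,L,L_1,\rho)$ to $(P,a,a_1,\rho_0)$.

*Step 3: inserting the twist.* Choose coordinates $(u,v,z)$ near $\rho$ with
$$\xi_w=\ker(dz-v\,du),\qquad\rho=\{u=z=0,\ 0\le v\le1\},$$
in which $L$ is the $u$-axis. In the front projection to the $(u,z)$-plane, $L_1$ crosses this axis at the origin with slope 1. With both strands oriented by $u$, the crossing is positive. The strip that joins the two strands by segments in the planes $u=\text{const}$ is tangent to $\xi_w$ along $\rho$. So it represents $R$ near $\rho$.

Insert a small zigzag in the front of $L_1$, with $z$ monotone along it. Put one cusp below the axis and one above it. The new front then crosses the axis only once, on the middle branch of the zigzag, with slightly negative slope. This can be done in an arbitrarily small neighbourhood of $\rho$.

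The new knot $L'$ is a stabilization of $L_1$, and $L_1$ is Legendrian isotopic to $L$. The strand of $L'$ passes the $u$-axis on the side $v<0$ instead of the side $v>0$. Smoothly, the positive half twist of the two strands has become a negative half twist. That is, a left-handed full twist has been inserted in the strip.

So $L\cup L'$ is smoothly isotopic to $J$ within the slab. Its Legendrian surgery coefficients relative to the page are $-1$ and $-2$, as required.

*Step 4: the contact structure.* By Step 1, Legendrian surgery on $L\cup L'$ gives a manifold with an open book of monodromy $\delta wx$. The binding and one page are disjoint from the surgery region. So the binding is still transverse, with self-linking number 1. The contact structure is tight by (F3), and (F4) completes the proof. ∎

### 5.3 Proof of Proposition 5.1

Use the notation of (F5), with either sign of stabilization, and put $\tau=t_{a'}\in\mathrm{Mod}(T_2)$. Here $\delta$ still denotes the twist about $\partial T$. By Lemma 5.2, the open books
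$$(T,\ \delta^{m+1}y^{-j}x^{-1})\qquad\text{and}\qquad(T_2,\ t_s\,\delta y^{-j}x^{-1}\tau^m)$$
support the same contact manifold.

The curves $a'$ and $b$ meet once, so $\tau y\tau=y\tau y$. Hence
$$\tau^m\cdot y\tau y^{-1}=y\tau y^{m-1}.$$
Perform Legendrian surgery on the nonseparating curve $y(a')$. The monodromy becomes $t_s\delta y^{-j}x^{-1}y\tau y^{m-1}$. Since $y$ commutes with $t_s$ and $\delta$, this is conjugate to
$$t_s\,w\,\tau,\qquad\text{where } w=\delta y^{-k}x^{-1}y .$$
By (F5), this open book describes Legendrian surgery on a stabilization of $L\subset Y_w$. We are free to choose the sign of that stabilization.

The class $w$ is conjugate to $\delta y^{1-k}x^{-1}$, so $\xi_w$ is tight by (F3). Since $x^{-1}yx=yxy^{-1}$, the class $wx$ is conjugate to $\delta xy^{-k}$, which is pseudo-Anosov. Choose the sign of stabilization that occurs in Lemma 5.3. By that lemma, one more Legendrian surgery produces $\xi_{\delta wx}$, and $\delta wx$ is conjugate to $\delta^2xy^{-k}$. ∎

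**Corollary 5.4.** *For every $k\ge1$, the contact structure supported by $\delta^2xy^{-k}$ has simply connected Stein fillings with arbitrarily large $b_2^+$.*

*Proof.* Take $m\ge\max(k,5)$ and $j=m+k-1$, so that $5\le j<2m$. The class
$$f=\delta^{m+1}y^{-j}x^{-1}=(\delta^my^{-j})\cdot(yx)^5y$$
is positive by Lemma 4.1. This factorization contains both $x$ and $y$, so $Z_f$ is simply connected.

Since $\Delta^2x^{-1}=y^2xy^2$, the class $f$ is conjugate to $h(2m+1,1,j-4)$. So $b_2^+(Z_f)=2m$ by Lemma 4.2. Now attach the two Stein 2-handles given by Proposition 5.1. ∎

## 6. The obstruction

We need an explicit form of the Calabi–Yau cap bound of [LMY]. We use the following results on a closed symplectic 4-manifold $(X,\omega)$ with $b_2^+>1$ and canonical class $K$.

- By Taubes [Ta], $K$ is a Seiberg–Witten basic class and $K\cdot[\omega]\ge0$, with equality only if $K$ is torsion. If $X$ is minimal, then $K^2\ge0$.
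- By Bauer [Bau] and Li [Li], if $K$ is torsion then $b_2^+\le3$.

**Proposition 6.1.** *Every Stein filling $Z$ of $\xi_{\delta^2}$ has $b_2^+(Z)\le2$ and $b_2^-(Z)\le18$.*

*Proof.* The structure $\xi_{\delta^n}$ has a standard concave cap $N_n$, the complement in $E(n)$ of the Lefschetz filling of $(xy)^{6n}$. This cap is a neighbourhood of two symplectic surfaces meeting once: a torus $F$ with $F^2=0$, and a sphere $B$ with $B^2=-n$.

Glue $N_n$ to any Stein filling of $\xi_{\delta^n}$. The symplectic form is exact on the filling. So its class is Poincaré dual to $\kappa B+\kappa'F$ for some real $\kappa,\kappa'$, and $\kappa=\omega(F)>0$. The adjunction formula gives $K\cdot F=0$ and $K\cdot B=n-2$. Hence
$$K\cdot[\omega]=(n-2)\kappa.\tag{1}$$

Let $X=Z\cup N_2$. Since $b_2^\pm(N_2)=1$, it suffices to show that $b_2^+(X)\le3$ and $b_2^-(X)\le19$. We use
$$K^2=2\chi+3\sigma=4-4b_1+5b_2^+-b_2^-.\tag{2}$$

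If $b_2^+(X)>1$, then $K$ is torsion by (1). So $b_2^+(X)\le3$, and (2) gives $b_2^-(X)\le19$.

Suppose $b_2^+(X)=1$. Attach to $Z$ the 24 handles given by $(xy)^{12}$, and cap with $N_4$ to obtain $X'$. By additivity, $\chi(X')-\chi(X)$ and $\sigma(X')-\sigma(X)$ do not depend on $Z$. Comparing $E(4)$ with $E(2)$ shows that they are $24$ and $-16$.

Thus $K_{X'}^2=K_X^2$, and $1-b_1+b_2^+$ increases by 4 from $X$ to $X'$. We have $b_1(X)\le b_1(N_2)=2$, because $H_1(\partial Z)\to H_1(Z)$ is onto. It follows that $b_2^+(X')\ge3$.

Blow down disjoint exceptional spheres $E_1,\dots,E_r$ in $X'$ to reach a minimal model. By the blow-up formula, both $K_{X'}$ and $K_{X'}-2E_i$ are basic classes. The adjunction inequality for the torus $F$ forces both to vanish on $F$. So $E_i\cdot F=0$. The area $\omega(E_i)=\kappa\,(E_i\cdot B)$ is positive, hence at least $\kappa$.

By (1) and Taubes' inequality for the minimal model,
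$$2\kappa=K_{X'}\cdot[\omega]\ge\sum_i\omega(E_i)\ge r\kappa .$$
Therefore $K_X^2=K_{X'}^2\ge-r\ge-2$. By (2), $b_2^-(X)\le11$. ∎

**Corollary 6.2.** *If $h$ is Stein and $f=h^{-1}\delta^2$ is positive, then $b_2^-(Z_f)\le18$.*

*Proof.* Attach the handles of a factorization of $f$ to a Stein filling of $\xi_h$. The result is a Stein filling of $\xi_{\delta^2}$. It contains a copy of $Z_f$, formed by these handles and a thickened slab of pages. ∎

**Proposition 6.3.** *Suppose $q\ge p+5d$, and either $1\le d\le3$, or $d=4$ and $p=0$. Then $h=h(d,p,q)$ is not Stein.*

*Proof.* Put $f=h^{-1}\delta^2$. In the first three cases below, Lemma 4.2 and Corollary 6.2 apply.

- If $d=4$ and $p=0$, then $f=y^q$ and $b_2^-(Z_f)=q-1\ge19$.
- If $d=3$ and $p=0$, then $f=\Delta^2y^q$ and $b_2^-(Z_f)=q+4\ge19$.
- If $d\in\{2,3\}$ and $p\ge1$, then $f$ is conjugate to $h(4-d,q,p)$. This class is positive by Lemma 4.1, and $b_2^-(Z_f)=5(4-d)-1+q-p\ge19$.
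- If $d=2$ and $p=0$, then $h^2=\delta^2y^{-2q}$ is not Stein, by the first case. So $h$ is not Stein, by (F2).
- If $d=1$, then $Y_h$ is an L-space [Ba1, Theorem 4.1], and $h$ is not positive by Theorem 1.3(1). So $h$ is not Stein, by Lisca's theorem [Lis]. ∎

## 7. Proofs of the genus one theorems

By Murasugi's classification of 3-braids (see [Ba1] or [Lis]), every $h\in\mathrm{Mod}(T)$ is conjugate to one of the following, with $d\in\mathbb Z$:

1. $\Delta^{2d}x^{p_1}y^{-q_1}\cdots x^{p_n}y^{-q_n}$ with $n,p_i,q_i\ge1$. Here $c=d/2$.
2. $\Delta^{2d}y^m$ with $m\in\mathbb Z$. Here $c=d/2$.
3. $\Delta^{2d}x^{-m}y^{-1}$ with $m=1,2,3$. Here $c=\frac d2-\frac16,\ \frac d2-\frac14,\ \frac d2-\frac13$ respectively.

**Lemma 7.1.** *Suppose $c(h)\ge2$ and $h$ is not conjugate to $\delta^2y^{-q}$ with $q\ge0$. Then some conjugate $h'$ of $h$ satisfies $h'\ge\delta^2xy^{-k}$ for some $k\ge1$.*

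*Proof.* In case 1 we have $d\ge4$. Deleting right-handed twists leaves $\delta^2xy^{-\sum q_i}$.

In case 2 with $d\ge5$, use $\Delta^2\ge x$. In case 2 with $d=4$ we have $m\ge1$, and $h$ is conjugate to $\delta^2x^m\ge\delta^2xy^{-1}$.

In case 3 we have $d\ge5$, so the normal form is at least $\delta^2\cdot\Delta^2x^{-3}y^{-1}$. Since $\Delta^2=yx^2yx^2$, the class $\Delta^2x^{-3}y^{-1}=yx^2yx^{-1}y^{-1}$ is conjugate to $xy$. Finally, $xy\ge xy^{-1}$. ∎

**Proof of Theorem 1.4.** By Lemma 7.1 and (F1), we obtain Stein fillings of $\xi_h$ by attaching 2-handles to the fillings of Corollary 5.4. They are simply connected and have arbitrarily large $b_2^+$.

The canonical contact structure on $\Sigma(2,3,r)$ is supported by the Milnor open book $(T,(xy)^r)$ [CNP], which has $c=r/6$. If $r\ge13$, the first assertion applies. If $r\le12$, then $(xy)^r\le\delta^2$, so every Stein filling embeds in a Stein filling of $\xi_{\delta^2}$. It then has $b_2^+\le2$ by Proposition 6.1. ∎

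**Proof of Theorem 1.2.** By Theorem 1.4, only the classes $\delta^2y^{-q}=h(4,0,q)$ remain. They are positive for $q\le19$ by Lemma 4.1, and not Stein for $q\ge20$ by Proposition 6.3. ∎

**Proof of Theorem 1.3(2).** If $d\ge5$, or if $d=4$ and $p\ge1$, then $h(d,p,q)\ge\delta^2xy^{-q-1}$. So $h(d,p,q)$ is Stein, by Corollary 5.4 and (F1). In the other cases, Lemma 4.1 and Proposition 6.3 show that it is Stein exactly when it is positive. ∎

**Proof of Theorem 1.1.** For the disc the statement is vacuous. Genus one follows from Theorem 1.2, because the exceptional classes have $c=2$. Higher genus was proved in Section 3. ∎

## References

[Ba1] J. Baldwin, *Heegaard Floer homology and genus one, one-boundary component open books*, J. Topol. 1 (2008).

[Ba2] J. Baldwin, *Contact monoids and Stein cobordisms*, Math. Res. Lett. 19 (2012).

[Bau] S. Bauer, *Almost complex 4-manifolds with vanishing first Chern class*, J. Differential Geom. 79 (2008).

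[BEV] K. Baker, J. Etnyre, J. Van Horn-Morris, *Cabling, contact structures and mapping class monoids*, J. Differential Geom. 90 (2012).

[BMV] R. İ. Baykur, N. Monden, J. Van Horn-Morris, *Positive factorizations of mapping classes*, Algebr. Geom. Topol. 17 (2017).

[BW1] V. Brejevs, A. Wand, *Stein-fillable open books of genus one that do not admit positive factorisations*, arXiv:2103.13250.

[BW2] V. Brejevs, A. Wand, *Stein-fillability and positivity in the mapping class group*, arXiv:2405.07707.

[CNP] C. Caubel, A. Némethi, P. Popescu-Pampu, *Milnor open books and Milnor fillable contact 3-manifolds*, Topology 45 (2006).

[DKP] E. Dalyan, M. Korkmaz, M. Pamuk, *Arbitrarily long factorizations in mapping class groups*, Int. Math. Res. Not. (2015).

[Er] D. Erle, *Calculation of the signature of a 3-braid link*, Kobe J. Math. 16 (1999).

[Et1] J. Etnyre, *Planar open book decompositions and contact structures*, Int. Math. Res. Not. (2004).

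[Et2] J. Etnyre, *Lectures on open book decompositions and contact structures*, Clay Math. Proc. 5 (2006).

[EV] J. Etnyre, J. Van Horn-Morris, *Fibered transverse links and the Bennequin bound*, Int. Math. Res. Not. (2011); arXiv:0803.0758.

[FM] B. Farb, D. Margalit, *A primer on mapping class groups*, Princeton University Press, 2012.

[HKM1] K. Honda, W. Kazez, G. Matić, *Right-veering diffeomorphisms of compact surfaces with boundary*, Invent. Math. 169 (2007).

[HKM2] K. Honda, W. Kazez, G. Matić, *Right-veering diffeomorphisms of compact surfaces with boundary II*, Geom. Topol. 12 (2008).

[Ho] K. Honda, *The topology and geometry of contact structures in dimension three*, Proc. ICM 2006; arXiv:math/0601144.

[IK] T. Ito, K. Kawamuro, *Essential open book foliations and fractional Dehn twist coefficient*, Geom. Dedicata 187 (2017).

[Li] T.-J. Li, *Quaternionic bundles and Betti numbers of symplectic 4-manifolds with Kodaira dimension zero*, Int. Math. Res. Not. (2006).

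[Lis] P. Lisca, *Stein fillable contact 3-manifolds and positive open books of genus one*, Algebr. Geom. Topol. 14 (2014), 2411–2430.

[LMY] T.-J. Li, C. Y. Mak, K. Yasui, *Calabi–Yau caps, uniruled caps and symplectic fillings*, Proc. London Math. Soc. 114 (2017).

[Or] S. Orevkov, *Quasipositivity problem for 3-braids*, Turkish J. Math. 28 (2004).

[St] E. Stenhede, *From the bundle of cooriented lines to unexpected genus-one open books on Seifert fibered contact manifolds*, arXiv:2612.11957.

[Ta] C. Taubes, *The Seiberg–Witten invariants and symplectic forms*, Math. Res. Lett. 1 (1994); *SW ⇒ Gr: from the Seiberg–Witten equations to pseudo-holomorphic curves*, J. Amer. Math. Soc. 9 (1996).

[Wa1] A. Wand, *Factorizations of diffeomorphisms of compact surfaces with boundary*, Geom. Topol. 19 (2015).

[Wa2] A. Wand, *Tightness is preserved by Legendrian surgery*, Ann. of Math. 182 (2015).

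[We] C. Wendl, *Strongly fillable contact manifolds and J-holomorphic foliations*, Duke Math. J. 151 (2010).
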